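\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The converse of Kra's theorem and its exceptions]{The converse of Kra's theorem:\\ a counterexample and a classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gekhtman and Markovic conjectured that a Teichm\"uller disk is a holomorphic retract of Teichm\"uller space only if its quadratic differential has no odd order zeros away from the punctures. We disprove this by showing that the ornithorynque is a retract of $\cT_{1,3}$. We then show that any other counterexample lies in one of three explicit loci of cyclic covers, of genus three or four. This determines the Teichm\"uller disks that are retracts of $\cT_{g,n}$ for all $g\neq 3,4$ and all $n$.
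\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Write $\cT_{g,n}$ for the Teichm\"uller space of genus $g$ surfaces with $n$ punctures. A nonzero quadratic differential $q$ on $X\in\cT_{g,n}$, with at worst simple poles at the punctures, generates a \emph{Teichm\"uller disk} $\tau_q:\bH\to\cT_{g,n}$. The disk is a \emph{holomorphic retract} if $F\circ\tau_q=\mathrm{id}$ for some holomorphic $F:\cT_{g,n}\to\bH$. We then say that $q$ \emph{generates a retract}, and call $F$ a \emph{retraction} for $q$.

By a theorem of Kra \cite{Kra}, see also McMullen \cite[Theorem 4.1]{Mc}, this happens whenever all odd order zeros of $q$ are at punctures. Markovic \cite{Ma} found the first disks that are not retracts, and Gekhtman--Markovic \cite{GM} conjectured that Kra's condition is necessary. They proved this in $\cT_{0,5}$, and Lin--Su \cite{LS} proved it in $\cT_{0,6}$. The strongest results so far are due to Apisa--Aygun--Novikov--Zimmer \cite{AANZ}. They proved the conjecture in genus zero, in genus one apart from the ornithorynque, and for almost every differential outside five families of strata.

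Let $\cL_{k,m}$ be the locus of pairs
\[
X:\ y^k=f(x),\qquad q=\frac{dx^2}{f(x)},
\]
where $f$ is a polynomial of degree $m$ with distinct roots. The \emph{ornithorynque} of Forni--Matheus \cite{FM} is $\cL_{3,3}\subset\cQ(1^3,-1^3)$. We show that it is a counterexample.

\begin{thm}\label{T:Orni}
The Teichm\"uller disk of the ornithorynque is a holomorphic retract of $\cT_{1,3}$. In particular, the converse of Kra's theorem is false.
\end{thm}

Our second result applies to every disk in every Teichm\"uller space.

\begin{thm}\label{T:Main}
Suppose that $q$ generates a retract of $\cT_{g,n}$ and has an odd order zero that is not a puncture. Then, disregarding punctures, $(X,q)$ belongs to $\cL_{3,3}$ or to one of
\[
\cL_{3,4}\subset\cQ(4,1^4),\qquad \cL_{3,5}\subset\cQ(7,1^5),\qquad \cL_{5,3}\subset\cQ(3^4).
\]
\end{thm}

The last three loci have genus $3$, $4$ and $4$. Retractions can be composed with the maps that forget punctures, so we obtain the following.

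\begin{cor}
Let $g\neq3,4$. A quadratic differential generates a retract of $\cT_{g,n}$ if and only if either all of its odd order zeros are at punctures, or it is an ornithorynque, possibly with extra punctures. In particular, the converse of Kra's theorem holds for $g=2$ and for all $g\ge5$.
\end{cor}

We have not been able to decide whether $\cL_{3,4}$, $\cL_{3,5}$ and $\cL_{5,3}$ generate retracts. They are the only cases left open.

Theorem \ref{T:Main} has two ingredients. For a component $\cC$ of a stratum, let $\cR\subset\cC$ be the set of differentials that generate retracts. It is a finite union of invariant subvarieties, and we call the maximal ones its \emph{components}. The first ingredient removes the five exceptions in \cite[Theorem 1.3]{AANZ}.

\begin{thm}\label{T:Generic}
If the differentials in $\cC$ have an odd order zero that is not a puncture, then $\cR\neq\cC$.
\end{thm}

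By work of Gekhtman--Markovic and Apisa--Wright, this reduces the problem to cylinder-free loci of covers. There are infinitely many of these \cite{AW,AB}, and they have not been classified. The second ingredient is a new obstruction that applies to them.

\begin{thm}\label{T:Isom}
Let $\cM$ be a component of $\cR$. The Kontsevich--Zorich cocycle preserves a measurable inner product on the normal bundle of $\cM$ in $\cC$. In particular, all Lyapunov exponents of this bundle vanish.
\end{thm}

A Teichm\"uller disk is a retract exactly when the Carath\'eodory and Teichm\"uller metrics agree on it \cite[Lemma 1.3]{GM}. So our results also determine where these two metrics agree when $g\neq3,4$.

\subsection*{Organization}
Section \ref{S:Prelim} states the earlier results that we use. Theorem \ref{T:Orni} is proved in Section \ref{S:Orni} and Theorem \ref{T:Isom} in Section \ref{S:Isom}. In Section \ref{S:Covers} we deduce Theorem \ref{T:Main}, assuming Theorem \ref{T:Generic}, which is proved in Section \ref{S:Five}.

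\section{Preliminaries}\label{S:Prelim}

By Kra's theorem we may assume throughout that $q$ has an odd order zero. Let $\Sigma\subset X$ be the set of zeros and punctures. A stratum fixes the order of each point of $\Sigma$ and whether it is a puncture. Points of $\Sigma$ of order zero are called \emph{marked points}. The cone angle at $x$ is written $c_x\pi$, so that $x$ has order $c_x-2$.

Let $(\hat X,\omega)$ be the holonomy double cover and $\hat\Sigma$ the preimage of $\Sigma$. A subscript minus denotes the part of a cohomology group negated by the deck involution. Put $H=H^1_-(\hat X,\hat\Sigma;\bR)$. Period coordinates take values in $H\otimes\bC$, and $q+v$ denotes the nearby differential with periods $\omega+v$. The surface $\tau_q(\lambda)$ has periods $\Re\omega+\lambda\Im\omega$. The kernel of the projection $p:H\to H^1_-(\hat X;\bR)$ is the space of odd functions on $\hat\Sigma$. We normalize the intersection pairing so that $\langle\Re\omega,\Im\omega\rangle$ is the area of $q$.

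For a horizontal cylinder $C$, let $\theta_C\in H$ be the class of the form that equals $\Im\omega$ over $C$ and vanishes elsewhere. We write $F(q)$ for the value of a function $F$ at the point of $\cT_{g,n}$ underlying $q$.

\begin{thm}[{\cite[Theorem 4.1]{GM}}]\label{T:GM}
If $q$ is horizontally periodic and generates a retract, then there is a holomorphic $F:\cT_{g,n}\to\bH$ such that
\[
F(q+\xi)=i+\langle\Re\omega,\xi\rangle/\operatorname{area}(q)
\]
for all small $\xi$ in the complex span of the classes $\theta_C$.
\end{thm}

For an invariant subvariety $\cM$, we regard $T\cM$ as a flat subbundle of $H$. Its image $p(T\cM)$ is symplectic \cite{AEM}. We call $\cM$ \emph{cylinder-free} if $\theta_C\in T\cM$ for every horizontal cylinder on every surface in $\cM$. It is a \emph{full locus of covers} of a stratum $\cQ_0$ if its surfaces are pullbacks under branched covers $\pi:X\to X_0$ of surfaces in $\cQ_0$, and $T\cM=\pi^*T\cQ_0$. Here the distinguished set $\Sigma_0\subset X_0$ consists of $\pi(\Sigma)$ and the poles.

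\begin{thm}[\cite{GM}, {\cite[Section 1.5]{AW}}]\label{T:AW}
The set $\cR$ is closed and $\mathrm{GL}^+(2,\bR)$-invariant, and so is a finite union of invariant subvarieties by \cite{EM,EMM}. Its components are cylinder-free. If $\cR\neq\cC$, they are full loci of covers of genus zero strata.
\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{AANZ}}]\label{T:AANZ}
Theorem \ref{T:Generic} holds unless $\cC$ becomes, after marked points are forgotten, a component of
\[
\cQ(5,-1),\quad\cQ(4,1,-1),\quad\cQ(2,2,1,-1),\quad\cQ(9,-1)\quad\text{or}\quad\cQ(6,3,-1).
\]
\end{thm}

We need two results on the Kontsevich--Zorich cocycle. Define
\[
w(c)=c+2/c\quad\text{for odd }c,\qquad w(c)=c-4/c\quad\text{for even }c.
\]

\begin{thm}[{\cite[Theorem 2]{EKZ}}, \cite{AMY}]\label{T:EKZ}
Let $\Lambda$ be the sum of the nonnegative Lyapunov exponents of $H^1_-(\hat X;\bR)$ over an invariant subvariety, and let $c_{\rm area}$ be its area Siegel--Veech constant. Then
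\[
24\Lambda=\sum_{x\in\Sigma}w(c_x)+8\pi^2c_{\rm area}.
\]
In genus zero, $8\pi^2c_{\rm area}=-\sum_x(c_x-4/c_x)$.
\end{thm}

\begin{thm}[\cite{EFW}]\label{T:EFW}
Over an invariant subvariety, the algebraic hull of the cocycle on relative cohomology is, up to finite index, the stabilizer of the plane spanned by $\Re\omega$ and $\Im\omega$ in the Zariski closure of the monodromy group.
\end{thm}

\section{Proof of Theorem \ref{T:Orni}: The ornithorynque is a retract}\label{S:Orni}

We follow McMullen's proof of Kra's theorem, replacing the Jacobian of a curve by the intermediate Jacobian of a cubic threefold. Our threefolds are cyclic triple covers of $\bP^3$, of the kind that Allcock--Carlson--Toledo \cite{ACT} used to study cubic surfaces.

Given $(X;p_1,p_2,p_3)\in\cT_{1,3}$, the divisor $p_1+p_2+p_3$ embeds $X$ as a smooth plane cubic $C(x,y,z)=0$, with the punctures cut out by $z=0$. Since $\cT_{1,3}$ is contractible and Stein, the coordinates and the form $C$ can be chosen holomorphically over all of $\cT_{1,3}$. Define
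\[
V=\{C(x,y,z)+u^3=t^2z\}\subset\bP^4.
\]

This threefold is smooth. Indeed, a singular point satisfies $u=0$, $tz=0$, $C_x=C_y=0$ and $C_z=t^2$. If $t=0$, then $x=y=z=0$ because $X$ is smooth. If $z=0$, then $x=y=0$ because $C(x,y,0)$ has distinct roots, and so $t=0$.

The intermediate Jacobian $J(V)$ is a principally polarized abelian fivefold with lattice $H_3(V;\bZ)$, and it varies holomorphically with $V$ \cite{CG}. Any real symplectic basis $a_j,b_j$ of $H_3(V;\bR)$ extends to a flat basis over $\cT_{1,3}$. Write $b_j=\sum_kZ_{jk}a_k$ in the complex vector space $T_0J(V)$. The matrix $Z$ is holomorphic on $\cT_{1,3}$, and $\Im Z$ is positive definite by the Riemann bilinear relations. So $Z_{11}$ is a holomorphic map $\cT_{1,3}\to\bH$. It remains to choose the basis.

Parametrize the disk of the ornithorynque so that $\tau(\lambda)$ covers the pillowcase $E_\lambda/\pm1$, where $E_\lambda=\bC/(\bZ+\lambda\bZ)$. If $E_\lambda$ has Weierstrass equation $t^2z=f_\lambda(x,z)$, then $\tau(\lambda)$ is the cubic $y^3=f_\lambda(x,z)$, punctured along $z=0$. So, in coordinates that depend holomorphically on $\lambda$, its threefold is
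\[
V_\lambda=\{u^3-y^3=t^2z-f_\lambda(x,z)\}.
\]
The hyperplane $u=y$ meets $V_\lambda$ in a cone over $E_\lambda$. The rulings of this cone embed $E_\lambda$ in the surface of lines on $V_\lambda$, and the Abel--Jacobi map immerses that surface in $J(V_\lambda)$ \cite[Sections 11--12]{CG}. We obtain a nonzero homomorphism $E_\lambda\to J(V_\lambda)$.

Let $a,b\in H_3(V_\lambda;\bZ)$ be the images of $1,\lambda\in H_1(E_\lambda;\bZ)$. These are the cycles swept out by the rulings over two fixed loops, so they are flat in $\lambda$. In $T_0J(V_\lambda)$ they satisfy $b=\lambda a\neq0$, so the polarization is positive on the pair $(a,b)$. After rescaling both by the same real number, we can take them to be the vectors $a_1,b_1$ of a symplectic basis. Then $Z_{11}(\tau(\lambda))=\lambda$. \qed

\section{Proof of Theorem \ref{T:Isom}: Averaging retractions}\label{S:Isom}

Markovic \cite{Ma} and Gekhtman--Markovic \cite{GM} proved Theorem \ref{T:GM} by averaging a retraction along the horocycle of a periodic surface. We average over all of $\cM$ instead. Oseledets subspaces will take the place of cylinder deformations.

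For $\lambda=x+iy\in\bH$ let
\[
A_\lambda=y^{-1/2}\begin{pmatrix}1&x\\0&y\end{pmatrix}.
\]
These matrices form an amenable group $P$. The next lemma is a variant of Garnett's Liouville theorem for leafwise harmonic functions \cite{Ga}.

\begin{lem}\label{L:Liouville}
Let $P$ act on a probability space, preserving the measure. Suppose that each point $\zeta$ is measurably assigned a harmonic map $Q_\zeta$ from $\bH$ to the positive definite symmetric $r\times r$ matrices. Suppose also that $Q_{A_{x+iy}\zeta}(\lambda)$ and $Q_\zeta(x+y\lambda)$ differ by a change of basis that is independent of $\lambda$. If
\[
\liminf_{y\to\infty}\frac{\log\det Q_\zeta(iy)}{\log y}\le0
\]
almost everywhere, then almost every $Q_\zeta$ is constant.
\end{lem}

\begin{proof}
Put $L=\log\det Q_\zeta$, $\psi(\zeta)=L_y(i)$ and $\chi(\zeta)=L_x(i)$. Then $\psi(A_\lambda\zeta)=yL_y(\lambda)$ and $\chi(A_\lambda\zeta)=yL_x(\lambda)$. So the derivative of $\psi$ along the geodesic flow is $\psi+L_{yy}(i)$, and the derivative of $\chi$ along the horocycle flow is $L_{xx}(i)$. All of these functions are bounded by Harnack's inequality, so both derivatives have mean zero. Therefore
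\[
\int\psi=-\int\Delta L(i)=\int\operatorname{tr}\big((Q^{-1}Q_x)^2+(Q^{-1}Q_y)^2\big)(i).
\]
By the ergodic theorem, $\int\psi$ is the mean of $\lim L(iy)/\log y$, which is at most zero. Hence $Q_x(i)=Q_y(i)=0$ almost everywhere, and the lemma follows by invariance.
\end{proof}

Let $\mu$ be the affine probability measure on the unit area locus of $\cM$. The retractions for a given $q$ form a nonempty convex set, which is compact by Montel's theorem. If $F$ is a retraction for $q$, then $(F-x)/y$ is a retraction for $A_{x+iy}q$. So $P$ acts on the space of pairs $(q,F)$ modulo the mapping class group, and the action is affine on fibers. By amenability there is a $P$-invariant measure on this space that projects to $\mu$. Taking barycenters in the fibers gives a measurable $P$-equivariant choice of retractions $F_q$.

For small $v\in H$, expand
\[
\Im F_q(\tau_{q+v}(\lambda))=\Im\lambda+\sum_{k\ge1}u^q_k(\lambda,v),
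\]
where $u_k=u_k^q$ is homogeneous of degree $k$ in $v$ and harmonic in $\lambda$. Equivariance gives
\begin{equation}\label{E:Equiv}
u_k^{A_{x+iy}q}(\lambda,v)=y^{k/2-1}\,u_k^q(x+y\lambda,v).
\end{equation}
Equip $H$ with the norm $\|v\|_q=\sup_s|v(s)|/|\omega(s)|$ of \cite{AGY}, where $s$ runs over saddle connections. The cocycle is bounded in this norm over bounded times, so Oseledets' theorem applies. By \eqref{E:Equiv} and Poincar\'e recurrence, for each $k$ and almost every $q$ there are a constant $C$ and a sequence $y\to\infty$ along which
\begin{equation}\label{E:Decay}
|u_k(iy,v)|\le C\,y^{1-k/2}\,\|v\|^k_{A_{iy}q}\qquad\text{for all }v\in H.
\end{equation}

\begin{lem}\label{L:Tangent}
Let $E\subset H$ be a measurable $P$-invariant subbundle with no positive Lyapunov exponent as $y\to\infty$. Then $u_2\ge0$ on $E$. If all exponents of $E$ are negative, or if $u_2$ vanishes on $E$, then $E\subset T\cM$.
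\end{lem}

\begin{proof}
Suppose first that every $u_k$ vanishes on $E$. For small $v\in E$, the map $F_q\circ\tau_{q+v}$ is then a real translation, and so $q+v\in\cR$. Near almost every $q$, the set $\cR$ coincides with $\cM$ and is linear. Hence $E\subset T\cM$.

Otherwise, let $k$ be the first index for which $u_k$ does not vanish on $E$. By ergodicity, $k$ is almost everywhere constant. For any holomorphic $f:\bH\to\bH$, the function $\Im f(iy)/y$ is nonincreasing. Apply this to $F_q\circ\tau_{q+sv}$ with $v\in E$ and let $s$ decrease to $0$. We find that $u_k(iy,v)/y$ is nonincreasing. It tends to zero along a sequence by \eqref{E:Decay}, so it is nonnegative. By \eqref{E:Equiv}, $u_k\ge0$ on all of $\bH\times E$. In particular $k$ is even, and the first claim follows.

We now show that this case contradicts either of the two extra hypotheses. Let $U_q$ be the finite dimensional space spanned by the functions $u_k(\cdot,v)$ with $v\in E$. Either the exponents of $E$ are negative and $k\ge2$, or $k\ge4$. So \eqref{E:Decay} shows that every $u\in U_q$ satisfies
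\[
\liminf_{y\to\infty}\frac{\log|u(iy)|}{\log y}<0.
\]
The positive functions in $U_q$, normalized by $u(i)=1$, form a nonempty compact set. By amenability, $\mu$ lifts to a $P$-invariant measure on this measurable bundle of compact sets. Lemma \ref{L:Liouville} with $r=1$ shows that almost every $u$ is the constant $1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Isom}]
Let $N\subset H^1_-(\hat X;\bR)$ be the symplectic complement of $p(T\cM)$, and let $N'=p^{-1}(N)$. Then $H=T\cM+N'$ and $T\cM\cap N'\subset\ker p$. The exponents of $\ker p$ vanish, because its monodromy is finite.

The vectors of $N'$ with negative exponent form a subbundle, which is $P$-invariant because conjugation by $A_{iy}$ contracts the unipotent subgroup of $P$. By Lemma \ref{L:Tangent} this subbundle lies in $T\cM\cap N'$, so it is zero. Since $N$ is symplectic, all exponents of $N$, and hence of $N'$, vanish.

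By Lemma \ref{L:Tangent}, the quadratic form $u_2(\lambda,\cdot)$ is now positive semidefinite on $N'$. Its null space $K$ is independent of $\lambda$ by the minimum principle. So $K$ is $P$-invariant, and Lemma \ref{L:Tangent} gives $K\subset T\cM$. By \eqref{E:Decay}, Lemma \ref{L:Liouville} applies to $u_2$ on $N'/K$ and shows that it does not depend on $\lambda$. By \eqref{E:Equiv}, it is therefore a $P$-invariant inner product on $N'/K$. This induces one on the quotient $N'/(T\cM\cap N')=H/T\cM$.

Finally, $\mathrm{SL}(2,\bR)$ acts continuously and isometrically on the space of measurable inner products on $H/T\cM$. Here the metric is $\int\min(\mathrm{dist},1)\,d\mu$, where $\mathrm{dist}$ is the symmetric space distance in each fiber. By Mautner's lemma, a point fixed by $P$ is fixed by $\mathrm{SL}(2,\bR)$.
\end{proof}

\section{Proof of Theorem \ref{T:Main} given Theorem \ref{T:Generic}}\label{S:Covers}

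Let $q$ be as in Theorem \ref{T:Main}, and let $\cM$ be a component of $\cR$ containing it. By Theorems \ref{T:Generic} and \ref{T:AW}, $\cM$ is not a component of a stratum, and it is a cylinder-free full locus of covers $\pi:X\to X_0$ of a genus zero stratum $\cQ_0$. Choose such a presentation with the degree $d$ as small as possible. Then $d\ge2$.

\subsection{Preimages of cylinders}
Call a simple closed curve in $X_0\setminus\Sigma_0$ \emph{balanced} if the orders of the points on each side add up to $-2$. Core curves of cylinders are balanced. Conversely, the points on each side of a balanced curve span a tree with valences $c_x$, and we can glue two such trees to the ends of a cylinder. Since $\cQ_0$ is a $\bC^*$-bundle over a moduli space of pointed spheres, every balanced curve becomes the core of a horizontal one-cylinder surface after deforming $X_0$.

The following is close to the finer structure theorem of Apisa--Wright \cite[Theorem 8.1]{AW}. We derive the form that we need from Theorem \ref{T:AW}.

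\begin{prop}\label{P:Cycle}
The monodromy of $\pi$ along every balanced curve is a $d$-cycle.
\end{prop}

Suppose that $X_0$ has a single horizontal cylinder. Call the components of its preimage \emph{annuli}, and call the components of the preimages of the two boundary trees \emph{pieces}. A piece $V$ is \emph{orientable} if it has two disjoint lifts $V^\pm$ in $\hat X$. In that case the annuli above $V$ and the annuli below $V$ have the same total circumference. A piece containing an odd order zero is not orientable.

\begin{lem}\label{L:Pieces}
The number of annuli is one more than the number of orientable pieces. If $V$ is an orientable piece over a tree $T$, then the image of $V^+\cap\hat\Sigma$ in $\hat X_0$ is disjoint from its own image under the involution. In particular, $T$ contains no zeros, and no point of $V\cap\Sigma$ lies over a pole.
\end{lem}

\begin{proof}
For each annulus $A$, the class $\theta_A$ lies in $T\cM$ and so is a pullback. Pushing it forward shows that $p(\theta_A)$ is a nonzero multiple of $p(\Im\omega)$. So the classes $p(\theta_A)$ span a line. Linear relations among them correspond to odd functions on $\hat X$ that are constant on lifts of pieces and affine across annuli. The space of such functions has one dimension for each orientable piece. This proves the first claim.

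Take the function that is $\pm1$ on $V^\pm$ and zero on the other pieces. Its restriction to $\hat\Sigma$ lies in $T\cM\cap\ker p$, so it is the pullback of an odd function on $\hat\Sigma_0$. This proves the second claim. Finally, $T$ contains a pole, so its preimage in $\hat X_0$ is connected and $V^+$ maps onto it. The last claim follows, since all preimages of zeros lie in $\Sigma$ and the lift of a pole is fixed by the involution.
\end{proof}

\begin{lem}\label{L:Connected}
If one side of a balanced curve contains no zeros, then its preimage is connected.
\end{lem}

\begin{proof}
Suppose first that the other side contains a zero. Then all orientable pieces lie over the given side. If there are $a$ orientable and $b$ other pieces over it, counting annuli gives $a+1\ge2a+b$. So $a+b=1$.

It remains to treat the case in which $X_0$ is a pillowcase $\bC/G_0$, possibly with marked points. Let $G\subset G_0$ be generated by the affine holonomy of $X\setminus\Sigma$ and by the half-turns about the developed images of those points of $\Sigma$ that lie over poles. Then $\pi$ factors through the pillowcase $\bC/G$, and those points map to poles of $\bC/G$.

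We claim that $G=G_0$. Let $y,y'\in\Sigma$ lie over the same marked point of $X_0$, which we put in general position. If their images in $\bC/G$ were different, some regular closed geodesic of $\bC/G$ would contain the image of $y$ but not that of $y'$. The component of its preimage through $y$ would be orientable. The adjacent cylinders would then give an element of $T\cM\cap\ker p$ that is nonzero over $y$ and zero over $y'$, and such an element is not a pullback. So the images agree, and $\cM$ is also a full locus of covers of the surfaces $\bC/G$. The claim follows from the minimality of $d$.

Let $\Gamma$ be the bipartite graph whose vertices are the pieces and whose edges are the annuli. Let $V_0$ be a nonorientable piece. By Lemma \ref{L:Pieces},
\[
\sum_{V\text{ orientable}}(\deg V-2)+\sum_{V\text{ nonorientable}}\deg V=2,
\]
and all terms are nonnegative. So $\Gamma$ is a path from $V_0$ to a second nonorientable piece, a cycle through $V_0$, or a cycle joined to $V_0$ by a path. In the last case the annuli of the cycle have equal circumference, so the cycle is attached to one side of the trivalent piece and the path to the other.

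Give the annuli height $1$, and let $\ell$ be the largest distance from $V_0$ in $\Gamma$. Let $D_\ell$ be the group generated by the reflections of $\bR$ in $0$ and $\ell$. In all three cases, the distance to $V_0$ equals the developed height followed by the quotient map $\bR\to\bR/D_\ell=[0,\ell]$. Points of $\Sigma$ over poles lie on nonorientable pieces, which are at distance $0$ or $\ell$. Hence $G$ acts on heights through $D_\ell$. Since $G_0$ acts as $D_1$, we have $\ell=1$, and so $\Gamma$ has only two vertices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Cycle}]
By the two lemmas there is at most one orientable piece. So a balanced curve either has connected preimage, or has two preimages of degree $d/2$. In the second case the whole preimage of one side is an orientable piece. Suppose that the second case occurs. The two poles on that side have no preimages in $\Sigma$, so their monodromies $\alpha,\beta$ are involutions without fixed points.

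Assume first that $d>2$. Let $D$ be a disk containing only these two poles, and let $D'$ be its complement. By Lemma \ref{L:Connected}, $\langle\alpha,\beta\rangle$ is transitive. So $\alpha\beta$ has two orbits, and the involutions $(\alpha\beta)^j\alpha$ take any sheet to any sheet in the other orbit. Each of these involutions is the monodromy of a simple loop in $D$ around one pole.

Let $\sigma$ be the monodromy of a simple loop in $D'$ enclosing points of total order $-1$. Then $(\alpha\beta)^j\alpha\sigma$ is the monodromy of a balanced curve, so it has no fixed point for any $j$. Hence $\sigma$ preserves both orbits of $\alpha\beta$. Such loops generate $\pi_1(D'\setminus\Sigma_0)$, because a point of order $k$ can be enclosed together with $k+1$ poles. So the preimage of $D'$ is disconnected. But $D'$ contains a disk with just two poles in it, whose preimage is connected by Lemma \ref{L:Connected}. This is a contradiction.

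Now assume that $d=2$. Let $S\subset\Sigma_0$ be the symmetric difference of the set of odd order points and the set of branch points. It has even size, and it contains the image $x$ of an odd order zero of $X$. By Lemma \ref{L:Connected} it contains at most one pole. Choose $x'\in S\setminus\{x\}$, taking this pole if it exists. Consider a balanced curve that encloses $x$, $x'$ and some branched poles. It encloses an even number of branch points, so it has two preimages.

By Lemma \ref{L:Pieces}, the other side has an orientable preimage and contains only poles with no preimage in $\Sigma$ and unbranched marked points with one preimage in $\Sigma$. So $X$ is branched over all poles other than $x'$, and over $x'$ exactly when its order is even. This is the description of a hyperelliptic component \cite{La}, with freely moving marked points added. Hence $\cM$ is a component of a stratum, a contradiction.
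\end{proof}

\subsection{Constraints on the branching}
The product of the monodromies around any two poles is a $d$-cycle. Comparing signs for three poles shows that a $d$-cycle is even. So $d$ is odd, and all poles have monodromy of the same sign $\varepsilon$. A point of order $k$ is enclosed with $k+2$ poles by a balanced curve, so its monodromy has sign $\varepsilon^k$.

When $X_0$ has one horizontal cylinder, so does $X$, and each of its two boundary circles is glued to itself. A \emph{chord} is an arc of a boundary circle whose endpoints are glued together to form a regular point. The next lemma extends the argument of \cite[Proposition 4.1]{AANZ}.

\begin{lem}\label{L:Chord}
The two boundary circles do not have chords of the same length. In particular, all poles of $X$ lie over a single pole of $X_0$.
\end{lem}

\begin{proof}
Two such chords span a parallelogram, whose other two sides form a closed geodesic that crosses the cylinder twice. By Proposition \ref{P:Cycle}, every nonhorizontal closed geodesic crosses it at least $2d$ times. For the second claim, note that a pole of $X$ gives chords of every small length, and that any two poles of $X_0$ are separated by a balanced curve.
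\end{proof}

By Proposition \ref{P:Cycle}, $c_{\rm area}(\cM)=c_{\rm area}(\cQ_0)/d$. By Theorem \ref{T:Isom}, $\Lambda(\cM)=\Lambda(\cQ_0)$. For $x\in\Sigma_0$, define its \emph{weight} to be $W_x=\sum_{\pi(y)=x}w(c_y)$. Theorem \ref{T:EKZ} now gives
\begin{equation}\label{E:Sum}
\sum_{x\in\Sigma_0}\delta_x=0,\qquad\text{where}\quad
\delta_x=W_x-w(c_x)+\Big(1-\frac1d\Big)\Big(c_x-\frac4{c_x}\Big).
\end{equation}
For a pole, $\delta_x=W_x-6+3/d$. For a marked point, $\delta_x=W_x\ge0$.

\subsection{Degree three}
Let $d=3$. By Lemma \ref{L:Chord}, all poles but at most one have a $3$-cycle as monodromy. So $\varepsilon=1$, all monodromies are even, and $\pi$ is cyclic. The branched poles all have the same monodromy, since the product of any two is nontrivial.

The orders of the points of $\Sigma_0$ add up to $-4$. So by \eqref{E:Sum}, the numbers $\delta_x-\frac43(c_x-2)$ add up to $16/3$. Writing $c=c_x$, these numbers are as follows.
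\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cc}
&\text{branched}&\text{unbranched}\\\hline
c\text{ odd}&\frac43(c+2)-\frac4c&\frac43(c+2)+\frac4{3c}\\
c\text{ even}&\frac43(c+2)&\frac43(c+2)-\frac{32}{3c}
\end{array}
\]
The value is $0$ at a branched pole or an unbranched marked point. It is $16/3$ at an unbranched pole, a branched marked point, a branched simple zero or an unbranched double zero. In all other cases it is larger. So exactly one point has a nonzero value. Placing it at infinity shows that $\cM$ lies over $\cL_{3,m}$ with $m\in\{3,4,5,6\}$.

We exclude $m=6$ using the full strength of Theorem \ref{T:Isom}. Change coordinates so that $q=(x-x_0)^2dx^2/f(x)$, where $f$ has degree six. Then $\hat X$ is the curve $t^6=f(x)$, which does not depend on $x_0$. Let $\sigma$ generate its deck group. Choose a loop $\gamma$ in $\hat X$, based at a lift $\hat x_0$ of $x_0$, whose homology class is nonzero and is killed by $1-\sigma+\sigma^2$.

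Move $x_0$ along the projection of $\gamma$, keeping all other points fixed. The monodromy of this loop in $\cM$ is $v\mapsto v+R_v$, where $R_v\in\ker p$ takes the value $v(\sigma^j\gamma)$ at $\sigma^j\hat x_0$ and vanishes elsewhere. It fixes $T\cM$ pointwise, because $\sigma^2$ fixes $p(T\cM)$. The function $R_v$ sums to zero on each fiber of $\hat X\to\hat X_0$, so it lies in $T\cM$ only if it vanishes. The monodromy therefore acts on $H/T\cM$ as a nontrivial unipotent map. By Theorem \ref{T:EFW}, a power of it lies in the algebraic hull. This contradicts Theorem \ref{T:Isom}.

\subsection{Degree at least five}
Let $d\ge5$ and put $b=7/3-3/d$. Since $d$ is odd, each pole has a preimage with odd $c_y$. By Lemma \ref{L:Chord}, all poles but one satisfy $W_x\ge11/3$ and so $\delta_x\ge-b$. The remaining pole has $\delta_x\ge-b-2/3$. The number of poles is four more than the total order of the zeros, so \eqref{E:Sum} gives
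\[
\sum_{x\text{ a zero}}\big(\delta_x-b(c_x-2)\big)\le10-12/d.
\]
We have $W_x\ge d(c-4/c)$ when $c=c_x$ is even, and $W_x\ge d(c-1/c)$ when it is odd. The resulting lower bounds for a term on the left increase with $c$. At $c=4$ and $c=3$ they are
\[
3d+\frac3d-\frac{14}3\qquad\text{and}\qquad\frac{8d}3+\frac4{3d}-\frac{13}3.
\]
Both exceed $10-12/d$. So $X_0$ has no zeros, and \eqref{E:Sum} becomes
\[
D:=24-\sum_xW_x=12/d.
\]
Thus $0<D\le12/5$, and the numerator of $D$ in lowest terms is $4$ or $12$.

The \emph{type} of a pole is the list of cycle lengths $c\neq2$ of its monodromy. At most one of the four types contains a $1$. The number $K=\sum(c-2)$ is odd, and the monodromy has sign $(-1)^{(d+K)/2}$. So all four poles have the same value of $K$ modulo $4$. A branched marked point has even monodromy, so its weight is $16/3$, $6$, or at least $48/5$.

\smallskip
\emph{Case 1: $K\equiv3$.} The types of weight less than $51/5$ are these.
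\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{ccccccc}
(1)&(5)&(3,4)&(1,6)&(1,4,4)&(9)&(1,1,3)\\
3&\frac{27}5&\frac{20}3&\frac{25}3&9&\frac{83}9&\frac{29}3
\end{array}
\]
Any three poles have total weight at least $69/5$, so no other type occurs. All four have total weight at least $96/5$, so no marked point is branched. Three poles of type $(5)$ and a fourth of type $(5)$, $(3,4)$ or $(1)$ give $D=\frac{12}5,\frac{17}{15},\frac{24}5$. The other choices with $D>0$ have one pole of type $(1)$, and give $D=\frac{53}{15},\frac{34}{15},1,\frac{44}{45}$. So $d=5$, and all four poles have type $(5)$.

\smallskip
\emph{Case 2: $K\equiv1$.} Every pole has weight at least $11/3$, and hence less than $13$. The possible types are these.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{cccccc}
(3)&(1,4)&(7)&(4,5)&(3,6)&(1,1,1)\\
\frac{11}3&6&\frac{51}7&\frac{42}5&9&9\\\hline
(3,4,4)&(1,3,3)&(1,8)&(11)&(1,4,6)&(1,1,5)\\
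\frac{29}3&\frac{31}3&\frac{21}2&\frac{123}{11}&\frac{34}3&\frac{57}5\\\hline
(1,4,4,4)&(4,9)&(6,7)&(1,1,3,4)&(3,3,5)&(5,8)\\
12&\frac{110}9&\frac{265}{21}&\frac{38}3&\frac{191}{15}&\frac{129}{10}
\end{array}
\]
The marked points have total weight $0$, $16/3$ or $6$. We sort the possibilities by the number of poles of type $(3)$.
\begin{itemize}
\item If there is at most one, then $D\le24-\frac{11}3-6-\frac{102}7<0$.
\item If there are two, then no marked point is branched, and the positive values of $D$ are $\frac{71}{21},\frac{34}{15},\frac53,1,\frac{44}{21},\frac{103}{105},\frac8{21}$.
\item If there are three, the values of $D$ in $(0,\frac{12}5]$ are $\frac{20}{11},\frac53,\frac85,1,\frac79,\frac8{21},\frac13,\frac4{15},\frac1{10}$. Only $\frac53$, $1$ and $\frac8{21}$ arise with a branched marked point.
\item If there are four, then $D\ge\frac{10}3$.
\end{itemize}
So $D=4/15$ and $d=45$, and the types are $(3),(3),(3),(3,3,5)$.

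\smallskip
In both cases the marked points are unbranched, so we forget them. The next two lemmas complete the proof of Theorem \ref{T:Main}. In each, the horizontal saddle connections of $X_0$ have length $1$, so that the cylinder of $X$ has circumference $2d$.

\begin{lem}
In Case 1, $X$ belongs to $\cL_{5,3}$.
\end{lem}

\begin{proof}
Each boundary circle consists of ten unit sides, indexed by $\bZ/10$. The indices of two glued sides differ by an odd number, which is not $\pm1$ because $X$ has no poles. By Lemma \ref{L:Chord}, one circle uses only the difference $5$ and the other only the differences $\pm3$. The graph joining $j$ to $j\pm3$ is a $10$-cycle, and both of its perfect matchings are invariant under $j\mapsto j+2$. So rotating the cylinder by $2$ is a deck transformation, and $\pi$ is cyclic.

The four monodromies are nonzero elements of $\bZ/5$ that sum to zero, and no two of them are opposite. Up to order and a common factor, they are $1,1,1,2$. Placing the last pole at infinity gives the claim.
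\end{proof}

\begin{lem}
Case 2 does not occur.
\end{lem}

\begin{proof}
Take the zeros over two poles of type $(3)$. In a periodic direction that separates these poles, join the two zeros by a segment crossing the cylinder once. This segment maps bijectively to a saddle connection of $X_0$. Make it horizontal.

One boundary of the horizontal cylinder is now a ribbon graph with two trivalent vertices and one face. Its boundary circle is therefore a hexagon with opposite sides glued. The three edges have odd lengths adding up to $45$, and one has length $1$. So some edge has length at least $23$, and it gives chords of every length in $(22,68)$. By Lemma \ref{L:Chord}, any two glued points on the other circle are within distance $22$.

The other graph has vertices of valence $3,3,3,5$, so its circle has $14$ sides. Orient this circle. Define the \emph{jump} of a side to be the signed distance, in $[-22,22]$, from its initial point to the terminal point of its partner. These two points are glued together. The jumps of two partners of length $l$ add up to $2l$, so the sum of all jumps is $90$.

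The jumps at any one vertex form a closed circuit, so their sum is a multiple of $90$. It must be $0$ at the trivalent vertices. So the five jumps at the last vertex add up to $90$. They are then all positive, and they cut the circle into five arcs. Each arc begins with a side and ends with its partner. It also contains a third side, because $X$ has no poles. This requires at least $15$ sides, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T:Generic}: Moving a zero in a pair of pants}\label{S:Five}

By Theorem \ref{T:AANZ}, we may assume that $\cC$ is one of the components listed there. Let $z$ be its odd order zero, which is not a puncture, and suppose that $\cR=\cC$. As in \cite{Ma,AANZ}, we will analytically continue the identity of Theorem \ref{T:GM}. Those papers make $z$ collide with another singularity. We instead move $z$ around a loop that is trivial in $\cT_{g,n}$, and find that $F$ is not single valued.

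\begin{lem}\label{L:Pants}
The component $\cC$ contains a one-cylinder surface whose ribbon graph has a connected subgraph $G$ with the following properties.
\begin{enumerate}
\item The vertices of $G$ are the zeros, and a neighborhood of $G$ is a pair of pants.
\item The numbers $k_0,k_1,k_\infty$ of half-edges that leave through the three boundary curves are odd.
\item The edges of $G$ can have any positive lengths, while the other edges and the height of the cylinder are arbitrarily large.
\end{enumerate}
\end{lem}

\begin{proof}
The table lists the sides along the top and bottom of the cylinder, and the resulting cyclic order of half-edges at the zero. The two edges of $G$ are in bold.
\[
\begin{array}{c|c|c|c}
&\text{top}&\text{bottom}&\text{half-edges at the zero}\\\hline
\cQ(5,-1)&12123&344&\mathbf1\,2\,\mathbf1\,2\,\mathbf3\,4\,\mathbf3\\
\cQ(9,-1)&123412345&566&\mathbf1\,2\,3\,4\,\mathbf1\,2\,3\,4\,\mathbf5\,6\,\mathbf5\\
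\cQ(9,-1)&1212334&56564&\mathbf1\,2\,\mathbf1\,2\,3\,4\,\mathbf6\,5\,\mathbf6\,5\,4
\end{array}
\]
Properties (1) and (2) can be read from the last column. Property (3) holds because the top and the bottom each contain both copies of an edge outside $G$. All three properties persist if we split a vertex of $G$ and add the new edge to $G$, or if we put marked points on the long edges.

The three genus two strata are connected \cite{La}, so the first row and its splittings cover them. The other two rows represent the two components of $\cQ(9,-1)$. The two components of $\cQ(6,3,-1)$ are represented by $12345123456/677$ and $12312445/676735$; for all four, see \cite[Table 1]{Zo}. These contract to the last two rows along the edges $5$ and $3$ respectively.
\end{proof}

\subsection{A loop of meromorphic differentials}
Extend the half-edges leaving $G$ to infinite rays, and glue a half-plane between each pair of consecutive rays. This gives a quadratic differential $\eta_0$ on $\bP^1$ with poles of order $k_j+2$ at $j=0,1,\infty$. Let $B$ be the configuration space of its zeros in $\bC\setminus\{0,1\}$. It belongs to the family
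\[
\rho^2\eta_b,\qquad \eta_b=c\,\frac{\prod_l(x-x_l)^{m_l}}{x^{k_0+2}(x-1)^{k_1+2}}\,dx^2,\qquad b=(x_l)\in B,\quad\rho\in\bC^*,
\]
where the constant $c$ is chosen so that $\eta_0=\eta_{b_0}$.

The holonomy cover of $\eta_b$ is the elliptic curve branched over $0,1,\infty,z$. The form $\sqrt{\eta_b}$ has no residues, so it defines an absolute cohomology class $h(b)$. This gives a holomorphic map $h:\tilde B\to\bC^2$ on the universal cover. Relative periods are local coordinates on the family \cite[Section 2]{BCGGM}, so $(b,\rho)\mapsto\rho h(b)$ is a submersion. Up to sign, the monodromy is that of the Legendre family. The periods of $\eta_0$ are integer combinations of the edge lengths of $G$. We choose these lengths so that $h_0=h(b_0)$ is rational and nonzero.

Let $\gamma\in\pi_1(B)$ move only $z$, along the commutator of the loops around $0$ and $1$. Its monodromy $M\in\mathrm{SL}(2,\bZ)$ has trace $18$, and so has no rational eigenvector. Put
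\[
v=Mh_0-h_0,\qquad a=\langle h_0,v\rangle\neq0,\qquad\phi(b)=\langle h(b),v\rangle.
\]
Then $\phi(b_0)=\phi(\gamma b_0)=a$.

The image of $(b,\rho)\mapsto\rho h(b)$ is open, contains $h_0$, and is invariant under scaling and monodromy. The monodromy group acts minimally on $\bR\bP^1$, so the image contains $v$. Hence $\phi$ has a zero, and $d\phi\neq0$ there. By adding loops around this zero, we find a path $b_t$ from $b_0$ to $\gamma b_0$ in $\tilde B\setminus\{\phi=0\}$ along which $\phi$ has winding number zero.

Put $\rho_t=a/\phi(b_t)$ and $\eta_t=\rho_t^2\eta_{b_t}$ for $0\le t\le1$. This is a closed loop with two properties.
\begin{enumerate}
\item[(a)] Its absolute periods move from $h_0$ to $h_0+v$ within the line $h_0+\bC v$.
\item[(b)] The leading coefficient of $\eta_t$ at each pole has winding number zero.
\end{enumerate}
The first holds because $\langle\rho_th(b_t),v\rangle=a$. The second holds because $\gamma$ is a commutator and $\rho_t$ has winding number zero.

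\subsection{Gluing the loop into a closed surface}
Near a pole of odd order $k+2$, a quadratic differential equals $\zeta^{k-2}d\zeta^2$ in a coordinate $\zeta$ that is infinite at the pole. This coordinate is unique up to a $k$th root of unity \cite[Section 6]{St}. Choose such coordinates for $\eta_t$ continuously in $t$. By (b), they return to their initial values. For a fixed large $r$, let $Y_t$ be the sphere with the three disks $|\zeta|>r$ removed.

By Lemma \ref{L:Pants}, there is a one-cylinder surface $q_0\in\cC$ of rational height that contains a copy of $Y_0$, disjoint from a core curve. Replacing $Y_0$ by $Y_t$ gives a path $q_t$ in $\cC$, which we lift to Teichm\"uller space.

The point of $\cT_{g,n}$ underlying $q_t$ depends only on the three parametrized disks in $\bP^1$ and on the zeros other than $z$. Shrinking the disks shows that a loop of such data is null-homotopic if the loop of these zeros is null-homotopic and the derivatives of the three parametrizations have winding number zero. Both conditions hold, by the choice of $\gamma$ and by (b). So \emph{$q_0$ and $q_1$ lie over the same point of $\cT_{g,n}$}.

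Each boundary circle of $Y_0$ has nontrivial holonomy, so its preimage has no anti-invariant cohomology. Hence $H$ is an orthogonal sum $H_Y\oplus H'$ of classes supported inside and outside $Y_0$. Only the $H_Y$ component of the periods varies along $q_t$. Let $L\subset H_Y$ be the preimage of $\bR v$ under $p$. By (a), the path $q_t$ is tangent to $L\otimes\bC$.

\subsection{The contradiction}
Let $\tilde v\in L$ be a generic lift of $v$, and put $q'=q_0+i\epsilon\tilde v$ for a small rational $\epsilon>0$. The absolute periods of $\Im\omega'$ are rational, so $q'$ is horizontally periodic. We claim that the span of its classes $\theta_C$ contains $L$.

The span contains $\Im\omega'$. It also contains $\Im\omega_0$, because the cylinder of $q_0$ persists and stays horizontal. So it contains $\tilde v$. Since $\tilde v$ is generic, the horizontal singular leaf through a lift of an even order zero contains no other point of $\hat\Sigma$. The element of $\ker p$ supported over this zero is then a combination of the classes of the adjacent cylinders. These elements span $L$ together with $\tilde v$, which proves the claim.

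Since $q'\in\cR$, Theorem \ref{T:GM} gives a holomorphic function $F$ on $\cT_{g,n}$ with
\[
F(q'+\xi)=i+\langle\Re\omega_0,\xi\rangle/\operatorname{area}(q')
\]
for all small $\xi\in L\otimes\bC$. This identity persists under analytic continuation along any path tangent to $L\otimes\bC$. Continue it along the segment from $q'$ to $q_0$ and then along $q_t$. By (a),
\[
F(q_1)-F(q_0)=\langle h_0,v\rangle/\operatorname{area}(q')\neq0.
\]
This is impossible, because $q_0$ and $q_1$ lie over the same point of $\cT_{g,n}$. \qed

\end{document}
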